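\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathbf e}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Off-diagonal terms in the form factor]{Off-diagonal terms in the spectral form factor of perturbed cat maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U_N$ quantise a time-reversal invariant Anosov map, obtained from a cat map by a small random kick which does not depend on $N$. For times $t$ between a multiple of $\log N$ and a small power of $N$, we prove that
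$\E|\Tr U_N^t|^2=2t-2t^2/N+2t^3/N^2+O(t^5/N^3)$.
These are the first three terms of the form factor of the circular orthogonal ensemble. The second one is the correction predicted by Sieber and Richter.
\end{abstract}

\maketitle

\section{Introduction}

According to the conjecture of Bohigas, Giannoni and Schmit \cite{BGS}, the levels of a typical quantised chaotic system are correlated like the eigenvalues of a large random matrix. For an $N\times N$ unitary propagator $U$, pair correlations are encoded in the \emph{form factor}, the mean value of $|\Tr U^t|^2$. In the presence of time-reversal symmetry the reference model is the circular orthogonal ensemble (COE). For $1\le t\le N$ its form factor is \cite{HKS}
\begin{equation}\label{e:COE}
F_N^{\rm COE}(t)=2t-2t\sum_{j=1}^t\frac1{N+2j-1}
=2t-\frac{2t^2}N+\frac{2t^3}{N^2}+O\Big(\frac{t^4}{N^3}\Big).
\end{equation}

The accepted dynamical explanation of \eqref{e:COE} writes $|\Tr U^t|^2$ as a sum over pairs of periodic orbits. Berry \cite{Ber} obtained the term $2t$ by pairing each orbit with itself and with its time reverse. The remaining terms are due to interference between different orbits. Sieber and Richter \cite{SR} derived $-2t^2/N$ from orbits which differ by the reversal of one loop, a mechanism related to weak localisation \cite{AL}. The third term was derived in \cite{HMBH}, and the whole series in \cite{MHB}. Similar calculations exist for quantum graphs \cite{BSW} and for a random phase model of spin chains \cite{KLP}.

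For Hamiltonian systems these derivations are heuristic. Certain families of pairs are summed, and no estimate is given for the exponentially many others, nor for the errors in the trace formula. Turning them into a theorem about an actual quantised system has remained an open problem.

On the rigorous side, Faure \cite{Fau} extended the trace formula for Anosov maps to any multiple of the Ehrenfest time $\log N$. Averaging over an ensemble of systems has been used to justify Berry's approximation: for hyperbolic surfaces of large genus by Rudnick \cite{Rud}, for random covers by Naud \cite{Nau}, and for random perturbations of Schr\"odinger operators by Moy \cite{Moy}. Gossart \cite{Gos} has a related result for transfer operators at logarithmic times. In all these works the contribution which survives is the diagonal one. To our knowledge, no off-diagonal term of the form factor has been established for the quantisation of a smooth chaotic system. We establish the first two.

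Our systems are perturbed cat maps \cite{BO}. Let $\T=\R/\Z$, and fix integers $K\ge3$, $p\ge16$ and a real function $V_0\in C^\infty(\T)$ with $\|V_0''\|_\infty<1/10$. Set
\begin{equation}\label{e:V}
V(q)=V_0(q)+\varepsilon\sum_{\nu\ge1}\nu^{-p}\big(\xi_\nu\cos2\pi\nu q+\xi'_\nu\sin2\pi\nu q\big),
\qquad W(q)=\frac K2q^2+V(q).
\end{equation}
The variables $\xi_\nu,\xi'_\nu\in[-1,1]$ are independent, with density proportional to $\exp(-1/(1-\xi^2))$. Of this density we only use the bound
\begin{equation}\label{e:char}
|\E\, e^{i\lambda\xi_\nu}|\le Ce^{-c|\lambda|^{1/2}},\qquad\lambda\in\R .
\end{equation}
The number $\varepsilon>0$ is fixed, and small enough that $\sup_{\xi,\xi'}\|V''\|_\infty<1/10$. The classical map is
$$
f(q,q')=(q',\,W'(q')-q)\qquad\text{on }\T^2 .
$$
Write $\ee(x)=e^{2\pi ix}$. For even $N$ the map is quantised by the symmetric unitary matrix
\begin{equation}\label{e:U}
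(U_N)_{jk}=N^{-1/2}\,\ee\Big(\frac N2W\Big(\frac jN\Big)+\frac N2W\Big(\frac kN\Big)-\frac{jk}N\Big),\qquad 0\le j,k<N .
\end{equation}

\begin{thm}\label{main}
There are constants $C_0,c_0>0$ such that, for all large even $N$ and all integers $t$ with $C_0\log N\le t\le N^{c_0}$,
$$
\E\,|\Tr U_N^t|^2=2t-\frac{2t^2}N+\frac{2t^3}{N^2}+O\Big(\frac{t^5}{N^3}\Big).
$$
All constants depend only on $K$, $p$, $V_0$ and $\varepsilon$.
\end{thm}

The perturbation \eqref{e:V} is a classical one. It does not depend on $N$, and it can be taken arbitrarily small in any prescribed $C^k$ norm. Averaging over classical perturbations was proposed by Zirnbauer (see \cite{NZ}). Some genericity is needed, since the spectra of the linear cat maps do not follow random matrix theory \cite{Kea}.

\begin{cor}\label{maincor}
Let $\ee(\theta_1),\dots,\ee(\theta_N)$ be the eigenvalues of $U_N$. Let $h$ be a trigonometric polynomial whose frequencies satisfy $C_0\log N\le|t|\le N^{c_0}$. Then $\E\sum_{j,k}h(\theta_j-\theta_k)$ differs from its COE value by $O\big(N^{-3}\sum_t|t|^5|\hat h(t)|\big)$.
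\end{cor}

The exponent $c_0$ is small, so we stay far below the Heisenberg time $t\asymp N$. The conjecture of \cite{BGS} at the scale of the level spacing is not proved here.

We never compute the action difference of two orbits. Averaging over $V$ forces the two histories in $|\Tr U_N^t|^2$ to visit nearly the same points. If we mark sufficiently many time windows on the first history, the second must then follow it through at least one window, up to an error $O(N^{-3})$. Summing over all pairs which agree on a long window erases the memory of the dynamics, and what happens between the windows can be summed exactly by unitarity. The coefficients of \eqref{e:COE} come from inclusion--exclusion over the windows.

Section~\ref{s:classical} treats the classical map, and counts pairs of orbits which visit the same points. In section~\ref{s:quantum} we write traces as integrals over coarse-grained histories, and section~\ref{s:average} carries out the average over $V$. The loss of memory is proved in section~\ref{s:relax}, and theorem~\ref{main} in section~\ref{s:form}. Throughout, $C$ and $c$ are positive constants which depend only on $K,p,V_0,\varepsilon$, and $\|x\|$ is the distance from a real number $x$ to $\Z$.

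\section{The classical map}\label{s:classical}

\subsection{Hyperbolicity}
An orbit of $f$ is a sequence in $\T$ satisfying
\begin{equation}\label{e:orbit}
x_{j-1}+x_{j+1}=W'(x_j).
\end{equation}
Since $2.9\le W''\le K+1$, the area-preserving map $f$ has invariant cones. It is therefore Anosov and mixing.

We quote one result, from Gou\"ezel and Liverani \cite[section 2]{GL}: correlations of a mixing area-preserving Anosov map decay exponentially, with constants which are uniform over the area-preserving maps in a $C^5$ neighbourhood. By compactness, for all $V$ with $\|V''\|_\infty\le1/10$ in a bounded subset of $C^{14}$,
\begin{equation}\label{e:mixing}
\Big|\int\varphi\,(\psi\circ f^n)-\int\varphi\int\psi\Big|\le Ce^{-cn}\|\varphi\|_{C^3}\|\psi\|_{C^3}.
\end{equation}

\begin{lem}\label{l:max}
Let $0<\theta<1$ and $b\ge0$. Suppose that the numbers $d_\alpha,\dots,d_\beta\ge0$ satisfy $d_{j-1}+d_{j+1}\ge(\theta+\theta^{-1})d_j-b$ for $\alpha<j<\beta$. Then
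$$
d_j\le\theta^{j-\alpha}d_\alpha+\theta^{\beta-j}d_\beta+\frac b{\theta+\theta^{-1}-2}.
$$
\end{lem}
\begin{proof}
The right side satisfies the hypothesis with equality. Hence the difference of the two sides has no positive interior maximum.
\end{proof}

With $\theta=2/5$ and $b=0$, the lemma applies to the distance between two real solutions of \eqref{e:orbit}. In the same way, two periodic orbits which stay within $\epsilon_1:=1/(K+4)$ of each other coincide.

Let $q$ be a real solution on an interval $I=[\alpha,\beta]$. At fixed $q_\alpha$, the derivatives $u_j=\partial q_j/\partial q_{\alpha+1}$ satisfy
\begin{equation}\label{e:growth}
u_\alpha=0,\qquad u_{\alpha+1}=1,\qquad u_{j+1}\ge\tfrac52u_j,\qquad u_\beta=\Delta_I(q).
\end{equation}
Here $\Delta_I(q)$ is the determinant of the tridiagonal matrix with diagonal entries $W''(q_j)$, $\alpha<j<\beta$, and off-diagonal entries $-1$. This matrix is bounded below by $0.9$, so $\log\Delta_I$ is uniformly Lipschitz in each $q_j$. Lemma~\ref{l:max} then gives the distortion bound
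\begin{equation}\label{e:dist}
\Delta_I(q)\le C\Delta_I(\tilde q)\qquad\text{if }|q_\alpha-\tilde q_\alpha|\le1\text{ and }|q_\beta-\tilde q_\beta|\le1 .
\end{equation}

\subsection{Orbits which visit the same points}
Let $\Gamma$ be the circle $\Z/t\Z$, or the disjoint union of two such circles. Its elements are called \emph{sites}. Let $\cP\subset\T^\Gamma$ be the set of solutions of \eqref{e:orbit}. We define
$$
\Phi(q)=\sum_{j\in\Gamma}\big(W(q_j)-q_jq_{j+1}\big),\qquad A_x=\big(\det\Phi''(x)\big)^{-1/2},
$$
and note that $\Phi''\ge0.9$. Let $r>0$ be small and let $L$ be a positive integer.

\begin{definition}
Two points $x,y\in\T^\Gamma$ are \emph{$r$-matched} if there is a permutation $\pi$ of $\Gamma$ with $\|x_j-y_{\pi(j)}\|\le r$ for all $j$.

A \emph{relation} of $x\in\cP$ is a linear form $R(q)=\sum_{a\in A}q_a-\sum_{b\in B}q_b$ with $\|R(x)\|\le6Kr$, where $A,B\subset\Gamma$ are disjoint and $|A|=|B|\in\{1,2\}$. Its support is $A\cup B$. A site is \emph{singular} for $x$ if it lies in the support of a relation.

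A \emph{chain} is a sequence of relations $R_1,\dots,R_k$ such that the support of each $R_\nu$ contains a site $j_\nu$ at distance $>L$ from the supports of $R_1,\dots,R_{\nu-1}$. The greatest length of a chain is denoted by $k(x)$.
\end{definition}

The union $\Sigma$ of the supports of a longest chain has at most $4k(x)$ elements. Every singular site lies within $L$ of $\Sigma$, since otherwise the chain could be extended.

\begin{lem}\label{l:follow}
Let $t\ge3$, and let $x,y\in\cP$ be $3r$-matched by $\pi$. If neither neighbour of $j$ is singular for $x$, then $\pi$ maps the neighbours of $j$ to those of $\pi(j)$.
\end{lem}
\begin{proof}
Let $a,b$ be the preimages of $\pi(j)\pm1$. Equation \eqref{e:orbit} for $x$ and for $y$ gives
$$
\|x_a+x_b-x_{j-1}-x_{j+1}\|\le6r+3(K+1)r\le6Kr .
$$
Unless $\{a,b\}=\{j-1,j+1\}$, cancelling common terms leaves a relation which involves $j-1$ or $j+1$.
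\end{proof}

The next estimate is in the spirit of the cluster counts of Gutkin and Osipov \cite{GO} for symbolic orbits.

\begin{pro}\label{p:count}
There are $C_1,c_1>0$ such that, if $t\ge3$ and $C_1\log t\le L\le\min(t,\,c_1\log\frac1r)$, then for all $k\ge0$
$$
\sum_{\substack{x,y\in\cP\ \ 3r\text{-matched}\\ k(x)\ge k}}A_xA_y\le Ct^2e^{-c_1Lk}.
$$
\end{pro}
\begin{proof}
We may assume $L\ge100$.

\emph{Step 1: an orbit with $k(x)=k$ is matched with at most $(4t)^{40k+2}$ orbits.}
Mark the sites within $L+1$ of $\Sigma$; there are at most $12kL$ of them. The unmarked sites form at most $4k+2$ arcs or circles. By lemma~\ref{l:follow}, $\pi$ is a translation or a reflection on each of these, and there are at most $4t$ such maps.

Once these maps are chosen, cut the complement of their images into at most $18k$ arcs of at most $L$ sites. For an arc starting at $b$, record $\pi^{-1}(b)$ and $\pi^{-1}(b+1)$. This gives at most $(4t)^{4k+2}(2t)^{36k}$ possible sets of data. By \eqref{e:orbit}, two orbits $y$ with the same data stay within $6r(K+2)^L$ of each other. This is less than $\epsilon_1$ if $c_1$ is small, so they coincide.

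\emph{Step 2: for given forms $R_\nu$ and sites $j_\nu$, $1\le\nu\le k$, the orbits for which these data form a chain satisfy}
\begin{equation}\label{e:prob}
\sum_xA_x^2\le C^{k+1}e^{-Lk/400}.
\end{equation}
Call a site free if its distance from all the supports exceeds $L/100$. At most $kL/8$ sites are not free. One circle contains at least $k/2$ of the sites $j_\nu$, so $t\ge kL/2$, and each circle has a free site.

Consider the two arcs of $\lfloor L/2\rfloor-1$ sites on either side of each $j_\nu$. These $2k$ arcs are disjoint, and at most $3k/8$ of them have no free site. Hence for at least $k/2$ indices $\nu$, which we call good, both arcs contain a free site. Cut $\Gamma$ at one free site in each of these arcs, and at one free site in any circle not yet cut. We obtain at most $2k+2$ intervals. For good $\nu$, the interval $I_\nu$ containing $j_\nu$ avoids the supports of $R_1,\dots,R_{\nu-1}$.

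For an interval $I=[\alpha,\beta]$, let $\Omega_I\simeq\T^2$ be the space of orbit segments on $I$, with the probability measure $dq_\alpha\,dq_{\alpha+1}$. Lift $x|_I$ to a real solution. Let $B_I(x)\subset\Omega_I$ come from the real solutions whose two end values are within $\epsilon_1/4$ of those of this lift. By \eqref{e:growth} and \eqref{e:dist}, $|B_I(x)|\ge c/\Delta_I(x)$. The Schur complement of $\Phi''(x)$ on the cut sites is bounded below by $0.9$, so
$$
A_x^2\le C^{k+1}\prod_I\Delta_I(x)^{-1}\le C^{k+1}\prod_I|B_I(x)|.
$$
By lemma~\ref{l:max}, points of the box $\prod_IB_I(x)$ stay within $\epsilon_1/2$ of $x$, so the boxes of different orbits are disjoint. The same lemma shows that on these boxes
$$
\|R_\nu(q)\|\le\delta:=6Kr+4(2/5)^{L/100}\le Ce^{-L/200}.
$$
It remains to bound the measure of these conditions in $\prod_I\Omega_I$.

Fix a good $\nu$, and fix the segments on all intervals other than $I_\nu=[\alpha,\beta]$. Let $b$ be the last site of $I_\nu$ in the support of $R_\nu$. At fixed $q_\alpha$ we use the lifted value $q_b$ as a coordinate. It runs over an interval of integer length, and its density varies by a bounded factor on each unit interval, by \eqref{e:dist}. By \eqref{e:growth},
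$$
1-\tfrac25-\tfrac4{25}\le|\partial R_\nu/\partial q_b|\le2 .
$$
So the condition $\|R_\nu\|\le\delta$ has conditional probability at most $C\delta$. Integrating over the spaces $\Omega_{I_\nu}$ in decreasing order of the good indices proves \eqref{e:prob}.

\emph{Step 3.} There are at most $(Ct^4)^k$ choices of data in step 2. For large $C_1$, the sum of $A_x^2$ over the matched pairs with $k(x)=k$ is therefore at most
$$
Ct^2\big(Ct^{44}e^{-L/400}\big)^k\le Ct^2e^{-Lk/800}.
$$
By symmetry, the sum of $A_y^2$ over all matched pairs is at most $Ct^2$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\section{The quantised map}\label{s:quantum}

\subsection{Notations}
From now on $N$ is large and even, $1\le t\le N^{1/(10p)}$, and $n=|\Gamma|$. We use the three scales
$$
\rho=N^{-2/5},\qquad w=N^{-1/3},\qquad r=N^{-1/(8p)}.
$$
A quantity is \emph{negligible} if it is $O(\exp(-N^{1/6}))$. An example is $N^{Cn}\exp(-cN^{1/5})$.

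We replace $V$ by its Fourier sum of degree $\lfloor1/\rho\rfloor$. This changes $V$ by $O(N^{-6})$, the matrix $U_N$ by $O(N^{-5})$ in norm, and $|\Tr U_N^t|^2$ by $O(tN^{-3})$. It thus suffices to prove the theorem for the new matrix, which we call $U$. Section~\ref{s:classical} applies uniformly to the new $V$, and $V'''$ is now uniformly bounded in the strip $|\operatorname{Im}q|\le\rho$. We put $F(t)=\E|\Tr U^t|^2$.

\subsection{Coarse-grained histories}
Let $\Lambda=(N^{-1}\Z/\Z)^\Gamma$. Let $G$ be the periodised Gaussian probability density on $\T^\Gamma$ with variance $w^2$ in each coordinate. The amplitude of a history $u\in\T^\Gamma$ is
\begin{equation}\label{e:T}
\cT(u)=N^{-n/2}\sum_{q\in\Lambda}\ee(N\Phi(q))\,G(q-u).
\end{equation}
By \eqref{e:U}, $\int\cT(u)\,du$ equals $\Tr U^t$ if $\Gamma$ is one circle, and $(\Tr U^t)^2$ if it is two. For a bounded measurable function $\Xi$ on $\T^\Gamma\times\T^\Gamma$ we write
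$$
\langle\Xi\rangle=\iint\Xi(u,v)\,\cT(u)\overline{\cT(v)}\,du\,dv .
$$

The amplitude $\cT$ is concentrated near periodic orbits, and we only need an upper bound for it. The use of Poisson summation below is standard for kicked maps, see \cite{Lak}.

\begin{pro}\label{p:loc}
For every $V$ and every measurable set $E\subset\T^\Gamma\times\T^\Gamma$,
$$
\iint_E|\cT(u)\cT(v)|\,du\,dv\le4\sum A_xA_y+\text{negligible}.
$$
The sum is over the pairs $(x,y)\in\cP^2$ lying within $r$ of a point of $E$ in every coordinate.
\end{pro}
\begin{proof}
Let $H$ be the integer matrix $\Phi''$ for $V=0$, and let $g(q)=\ee(N\Phi(q))G(q-u)$. Since $N$ is even, $g(q+l)=g(q)\,\ee(NHl\cdot q)$ for $l\in\Z^\Gamma$. Choose $\psi\in C_c^\infty(\R^\Gamma)$ whose integer translates sum to one. Apply Poisson summation to $\psi g$, and write the frequencies as $\omega-Hl$. With $\Phi_\omega(q)=\Phi(q)-\omega\cdot q$, this gives
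$$
\cT(u)=N^{n/2}\sum_{\omega\in\Z^\Gamma/H\Z^\Gamma}\ \sum_{l\in\Z^\Gamma}\int\psi(q-l)\,\ee(N\Phi_\omega(q))\,G(q-u)\,dq .
$$
Each $\Phi_\omega$ is uniformly convex and has one critical point $x$. This identifies the classes $\omega$ with the elements of $\cP$, and there are at most $(K+2)^n$ of them.

By non-stationary phase, the sum over $l$ is the limit as $\sigma\downarrow0$ of the integral over $\R^\Gamma$ with the factor $\exp(-\sigma\sum q_j^2)$ in place of $\psi$. We move each variable to the contour
$$
q_j=x_j+y_j+i\eta_j,\qquad \eta_j=\max(-\rho,\min(\rho,y_j)),\qquad y_j\in\R .
$$
There are numbers $h_j\ge2.9$ such that
\begin{align*}
\operatorname{Im}\Phi_\omega(q)&=\eta\cdot\nabla\Phi_\omega(x+y)+O\Big(\sum|\eta_j|^3\Big)\\
&=\sum(h_j-2)\eta_jy_j+\sum(\eta_j-\eta_{j+1})(y_j-y_{j+1})+O\Big(\sum|\eta_j|^3\Big)
\ \ge\ \frac12\sum\eta_jy_j .
\end{align*}
We may therefore set $\sigma=0$ on the new contour.

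Let $|y|$ be the Euclidean norm. For $|y|>\rho$ we have $\sum\eta_jy_j\ge\rho^2$, and this region contributes at most $C^n\exp(-N^{1/5})$ to $N^{n/2}\int|\ee(N\Phi_\omega)|\,|dq|$. For $|y|\le\rho$ we have $\operatorname{Im}\Phi_\omega=y\cdot\Phi''(x)y+O(\rho^3)$. As $N\rho^3\to0$, this region contributes at most
$$
(1+o(1))\,(2N)^{n/2}\int e^{-2\pi N\,y\cdot\Phi''(x)y}\,dy=(1+o(1))A_x .
$$
Finally, $|G(q-u)|\le\exp(n\rho^2/2w^2)\,G(\operatorname{Re}q-u)$, and $n\rho^2/w^2\to0$. The mass of $G$ outside the cube of radius $r/2$ is $O(\exp(-N^{1/2}))$. So the term of $\cT$ attached to $x$ has $L^1$ norm at most $2A_x$, and at most $C^n\exp(-N^{1/5})$ outside the cube of radius $r$ around $x$. We sum over $x$ and $y$.
\end{proof}

\section{Averaging over the perturbation}\label{s:average}

\begin{pro}\label{p:average}
Suppose that $\Xi$ does not depend on $V$, vanishes on all $r$-matched pairs, and satisfies $|\Xi|\le N$. Then $\E\langle\Xi\rangle$ is negligible.
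\end{pro}
\begin{proof}
Let $\Xi^\sharp$ be the convolution of $\Xi$ with $G\otimes G$. Then
\begin{equation}\label{e:paths}
\langle\Xi\rangle=N^{-n}\sum_{q,q'\in\Lambda}\Xi^\sharp(q,q')\,\ee\big(N\Phi(q)-N\Phi(q')\big).
\end{equation}
It suffices to show that each term has expectation $O(\exp(-cN^{1/5}))$. If $q,q'$ are $r/2$-matched, this holds because $\Xi^\sharp(q,q')$ is that small.

Otherwise, put $\mu=\sum_j(\delta_{q_j}-\delta_{q'_j})$ and $M=\lfloor N^{1/(2p)}\rfloor$. We claim that $|\hat\mu(\nu)|>1/M$ for some $1\le\nu\le M$. If not, every $1$-Lipschitz function $\varphi$ on $\T$ would satisfy
$$
\Big|\int\varphi\,d\mu\Big|\le\frac1M\sum_{0<|\nu|\le M}|\hat\varphi(\nu)|+2n\sum_{|\nu|>M}|\hat\varphi(\nu)|\le CnM^{-1/2}<\frac r2 .
$$
By Kantorovich duality and Birkhoff's theorem on doubly stochastic matrices, some permutation would match $q$ and $q'$ with total displacement less than $r/2$. This proves the claim.

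Consequently one of the independent variables $\xi_\nu,\xi'_\nu$ enters the phase in \eqref{e:paths} linearly, with a coefficient of modulus at least $\frac12\varepsilon NM^{-p-1}\ge N^{2/5}$. We conclude by \eqref{e:char}.
\end{proof}

\begin{cor}\label{c:moment}
For some $c>0$ and all $1\le t\le N^c$, we have $\E|\Tr U^t|^4\le Ct^2$. In particular $F(t)\le Ct$.
\end{cor}
\begin{proof}
Take two circles, so that $|\Tr U^t|^4=\langle1\rangle$. For bounded $t$, proposition~\ref{p:loc} suffices. Otherwise we discard the pairs which are not $r$-matched, by proposition~\ref{p:average}. We then apply proposition~\ref{p:loc}, followed by proposition~\ref{p:count} with $k=0$ and $L=\lceil C_1\log t\rceil$.
\end{proof}

\section{Relaxation property}\label{s:relax}

Let $\chi:\T\to[0,1]$ equal $1$ for $\|x\|\le r/2$ and $0$ for $\|x\|\ge2r$. On $N\times N$ matrices, with the Hilbert--Schmidt norm, we define
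$$
(\cM X)_{jk}=\chi\Big(\frac{j-k}N\Big)X_{jk},\qquad \cE X=\cM(UXU^*),\qquad \Pi X=\frac{\Tr X}N\,{\rm Id}.
$$
The operator $\cE$ propagates two histories which are constrained to stay close. It is a contraction, and $\cE\Pi=\Pi\cE=\Pi$.

\begin{pro}\label{p:relax}
For every $A\ge1$ and all $m\ge CA\log N$, we have $\|\cE^m-\Pi\|\le N^{-A}$, uniformly in $V$.
\end{pro}

This is a variant of the relaxation estimates for noisy quantum maps in \cite{FNW}. As in the quantum variance bound of \cite{DNW}, the proof combines an Egorov estimate at logarithmic times with exponential mixing.

\begin{proof}
Since $(\cE^{m_0}-\Pi)^j=\cE^{jm_0}-\Pi$, it suffices to find $m_0=O(\log N)$ with $\|\cE^{m_0}-\Pi\|\le N^{-1/3}$. Conjugation by a diagonal unitary commutes with $\cM$ and $\Pi$. We may thus replace $U$ by the matrix with entries $N^{-1/2}\ee(-jk/N)\,\ee(NW(k/N))$.

For integers $a,b$, consider the translation
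$$
T(a,b)=N^{-1/2}\sum_{k\bmod N}\ee\big(b(k+a/2)/N\big)\,|k+a\rangle\langle k| .
$$
These matrices form an orthonormal basis as $(a,b)$ runs over representatives modulo $N$, and $\cM$ multiplies $T(a,b)$ by $\chi(a/N)$. A direct computation gives
\begin{equation}\label{e:Q}
UT(a,b)U^*=\sum_{l\in\Z}\hat g_a(l)\,T(Ka+b+l,-a),
\end{equation}
where
$$
g_a(q)=\ee\Big(NV\Big(q+\frac a{2N}\Big)-NV\Big(q-\frac a{2N}\Big)\Big).
$$
We associate with $T(a,b)$ the Fourier mode $\ee(bq+aq')$ on $\T^2$. Formula \eqref{e:Q} then defines a unitary operator $Q$ on $L^2(\T^2)$. The same formula with $\ee(aV'(q))$ in place of $g_a(q)$ defines the classical evolution $Q_0\psi=\psi\circ f$. By Taylor's formula,
\begin{equation}\label{e:egorov}
\|g_a-\ee(aV')\|_\infty\le C|a|^3N^{-2}.
\end{equation}

Let $\tilde Q$ and $\tilde Q_0$ be obtained by keeping only the terms with $|l|\le|a|/2+N^{1/4}$. Both multipliers have the form $\ee(av)$, where $|v'|\le1/10$ and $v$ is bounded in $C^7$. Six integrations by parts show that the discarded coefficients are $O(|l|^{-6})$. For fixed $a$ the sum over $l$ is a convolution. So the truncation changes each operator by $O(1/N)$ in norm, on matrices as well as on $L^2(\T^2)$.

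The range of $\cE^2$ lies in the $\cE$-invariant span of the modes with $|a|,|b|\le2rN$. On this span the truncated sum involves no reduction modulo $N$, so that $\cE=\chi\tilde Q+O(1/N)$ there. Here $\chi$ stands for multiplication by $\chi(a/N)$.

A product of truncated operators is a sum over paths of modes $(a_j,-a_{j-1})$ which satisfy
\begin{equation}\label{e:chords}
|a_{j-1}|+|a_{j+1}|\ge\tfrac52|a_j|-N^{1/4}.
\end{equation}
Let $P$ project onto the modes with $|a|,|b|\le3N^{1/4}$, and $P'$ onto those with $|a|,|b|\le N^{1/2}$. Put $h=\lceil\log_2N\rceil$. Lemma~\ref{l:max} with $\theta=1/2$, applied to \eqref{e:chords}, gives for every $\ell\ge1$
\begin{align*}
(\chi\tilde Q)^{2h+\ell}&=(\chi\tilde Q)^h\,P(P'\tilde QP')^\ell P\,(\chi\tilde Q)^h\quad\text{on the above span},\\
P(P'\tilde Q_0P')^\ell P&=P\tilde Q_0^\ell P .
\end{align*}
By \eqref{e:egorov}, $P'\tilde QP'=P'\tilde Q_0P'+O(N^{-1/2})$. By \eqref{e:mixing} we can choose $\ell=O(\log N)$ with $\|PQ_0^\ell P-\Pi\|\le1/N$. Every factor has norm at most $1+O(1/N)$. Adding up the errors, we get
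$$
\cE^{2h+\ell+2}=\cE^h\,\Pi\,\cE^{h+2}+O(N^{-1/2}\log N)=\Pi+O(N^{-1/2}\log N).\qedhere
$$
\end{proof}

\section{The form factor}\label{s:form}

In this section $\Gamma=\Z/t\Z$. We choose the parameters in the following order.
\begin{itemize}
\item $L=\lfloor c_1\log(1/r)\rfloor$.
\item $J\ge5$ is a fixed integer such that $e^{-c_1LJ/8}\le N^{-4}$ for large $N$.
\item $m=O(\log N)$ satisfies $m\ge2L+3$ and $\|\cE^{m-1}-\Pi\|\le N^{-4J-4}$.
\item $c_0$ is so small that, for $t\le N^{c_0}$, the preceding sections apply, $C_1\log t\le L$, and $(2t+1)^{J+2}\le N$.
\end{itemize}
Let $Jm\le t\le N^{c_0}$. We fix disjoint arcs $Y_1,\dots,Y_J\subset\Gamma$ of $m$ sites each, called \emph{windows}.

\subsection{Inclusion--exclusion}
For $S\subset\{1,\dots,J\}$, a \emph{placement} of $S$ is an injective map $\iota:\bigcup_{i\in S}Y_i\to\Gamma$ which is a translation or a reflection on each window. It \emph{fits} a pair of histories $(u,v)$ if $\|u_j-v_{\iota(j)}\|\le r$ for all $j$ in its domain. Let $\Xi_S(u,v)$ be the number of placements of $S$ which fit. In particular $\Xi_\emptyset=1$, and $\E\langle\Xi_\emptyset\rangle=F(t)$.

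\begin{lem}\label{l:IE}
$\sum_S(-1)^{|S|}\,\E\langle\Xi_S\rangle=O(N^{-3})$.
\end{lem}
\begin{proof}
Put $\Theta=\sum_S(-1)^{|S|}\Xi_S$, so that $|\Theta|\le(2t+1)^J$. By proposition~\ref{p:average} we may restrict $\Theta$ to $r$-matched pairs. Let $(u,v)$ be $r$-matched by $\pi$, and lie within $r$ of $(x,y)\in\cP^2$. Then $\pi$ is a $3r$-matching of $x$ and $y$.

Suppose that some window $Y_i$ and its two adjacent sites contain no singular site of $x$. By lemma~\ref{l:follow}, $\pi|_{Y_i}$ is a placement of $\{i\}$, and it fits. Moreover, for $j\in Y_i$ there is no $j'\ne j$ with $\|u_j-u_{j'}\|\le2r$. This has two consequences. Any fitting placement defined on $Y_i$ agrees there with $\pi$. Any fitting placement of other windows has image disjoint from $\pi(Y_i)$. So adding $\pi|_{Y_i}$ is a bijection between the fitting placements of $S$ and of $S\cup\{i\}$, for $i\notin S$. Hence $\Theta(u,v)=0$.

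If $\Theta(u,v)\ne0$, every window therefore lies within $L+1$ of the set $\Sigma$ of $x$. Since $m\ge2L+3$, each point of $\Sigma$ is this close to at most two windows. Thus $k(x)\ge J/8$. Propositions~\ref{p:loc} and~\ref{p:count} bound the contribution of these pairs by $C(2t+1)^Jt^2N^{-4}\le CN^{-3}$.
\end{proof}

\subsection{The value of a placement}
Let $s=|S|\ge1$. The windows of $S$ have $2s$ ends. The $s$ gaps between consecutive windows of $S$ pair off these ends; we call them the \emph{old} gaps. A placement $\iota$ defines a second pairing, by the \emph{new} gaps between the images. The length of a gap is its number of sites, which may be zero.

The two pairings together form loops, in which old and new gaps alternate. The \emph{exponent} of a loop is the total length of its old gaps minus that of its new gaps. The exponents sum to zero.

\begin{lem}\label{l:value}
The contribution of a placement to $\langle\Xi_S\rangle$ is
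$$
N^{-s}\prod_{\text{loops}}\Tr U^{\text{exponent}}+O(N^{-4}).
$$
\end{lem}
\begin{proof}
We use \eqref{e:paths}. Since $\iota$ is injective, the Gaussian convolution of the fitting condition factorises as $\prod_j\chi(q_j-q'_{\iota(j)})$, with $0\le\chi\le1$. Up to $O(\exp(-N^{1/2}))$, the function $\chi$ equals $1$ for $\|x\|\le r/2$ and $0$ for $\|x\|\ge2r$. At negligible cost we give it exactly these values.

Now sum over the interior sites of one window and of its image. As $U$ is symmetric, the orientation of the image plays no role. The result is a matrix element of $\cE^{m-1}\cM$, namely
$$
N^{-1}\delta_{kk'}\delta_{ll'}+O(N^{-4J-4}).
$$
Here $k,l$ are the indices at the two ends of the window, and $k',l'$ those at their images.

An old gap of length $\ell$ contributes a matrix element of $U^{\ell+1}$. A new gap of length $\ell$ contributes one of $\overline U^{\,\ell+1}=U^{-\ell-1}$. These elements have modulus at most one, and $4s$ end indices remain to be summed, so the total error is $O(N^{-4})$. In the main term all the matrices are symmetric, and the sum over the indices of a loop is the trace of their product.
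\end{proof}

Let $G_1,\dots,G_s$ be the lengths of the old gaps, in cyclic order. We put
$$
g_i=G_i+\tfrac12,\qquad \gamma=\sum_ig_i=t-s\big(m-\tfrac12\big),\qquad H(G)=\sum_{\ell=1}^GF(\ell).
$$

\begin{lem}\label{l:expand}
For $S\ne\emptyset$,
$$
\E\langle\Xi_S\rangle=2t\Big(1+\frac{(s-1)\gamma}N+\frac{Z(S)}{N^2}\Big)+O\Big(\frac{t^5}{N^3}\Big),
$$
where
\begin{multline}\label{e:Z}
Z(S)=(s-1)\sum_iH(G_i)+2\sum_{i<j<k}\Big((g_i+g_j+g_k)^2-\tfrac14\Big)\\
+\sum_{i<j<k<l}\Big((g_i+g_j)(g_k+g_l)+(g_i+g_l)(g_j+g_k)+3(g_i+g_k)(g_j+g_l)\Big).
\end{multline}
\end{lem}
\begin{proof}
A placement is determined by three choices:
\begin{itemize}
\item a new pairing which joins the windows into a single circle;
\item lengths for the new gaps, with sum $t-sm$;
\item one of the $2t$ identifications of the resulting circle with $\Gamma$.
\end{itemize}
There are at most $N$ placements, so the errors in lemma~\ref{l:value} add up to $O(N^{-3})$.

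Suppose that a placement has $s-d$ loops, of which $z$ have a non-zero exponent. Then $z\ne1$. Let $z'=\min(z,4)$. By corollary~\ref{c:moment}, H\"older's inequality and the bound $|\Tr U^\ell|\le N$, the main term in lemma~\ref{l:value} has expectation $O(t^{z'/2}N^{-d-z'})$. All placements with $d+z\ge4$ therefore contribute $O((2t)^Jt^2N^{-4})=O(N^{-3})$.

Given the pairing and the exponents, there are $O(t^d)$ choices of lengths. So the number of placements with given $d$ and $z$ is $O(t^{d+1})$ if $z=0$, and $O(t^{d+z})$ if $z\ge2$. Those with $d+z=3$ thus contribute $O(t^5N^{-3})$. We list the remaining cases, omitting the factor $2t$.

\emph{Case $d=z=0$.} The new gaps are the old ones. The contribution is $1$.

\emph{Case $d=1$, $z=0$.} Two gaps $i<j$ are reconnected. Of the two possible switches, one reverses an arc and the other splits the circle, so only the first is allowed. There are $G_i+G_j+1=g_i+g_j$ choices of lengths. The contribution is $N^{-1}\sum_{i<j}(g_i+g_j)=N^{-1}(s-1)\gamma$.

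\emph{Case $d=0$, $z=2$.} One gap $i$ is shortened by some $1\le\ell\le G_i$, and one of the other $s-1$ gaps is lengthened by $\ell$. Each such choice has expectation $N^{-2}F(\ell)$. This gives the first sum in \eqref{e:Z}.

\emph{Case $d=2$, $z=0$, with a loop through three old gaps.} Three arcs can be joined into a circle in $8$ ways. One is the original way, and three change only two gaps, which leaves $4$. The lengths can be chosen in
$$
\binom{G_i+G_j+G_k+2}2=\frac12\Big((g_i+g_j+g_k)^2-\frac14\Big)
$$
ways. This gives the second sum.

\emph{Case $d=2$, $z=0$, with two loops through two old gaps each.} If the two pairs of gaps are not interlaced, both switches must be reversals. If they are interlaced, a splitting switch on one pair is repaired by either switch on the other, while two reversals disconnect the circle. So $3$ of the $4$ combinations are allowed. This gives the last sum.
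\end{proof}

The reconnections in the last two cases correspond to the encounter diagrams of \cite{HMBH,MHB}.

\begin{proof}[Proof of theorem~\ref{main}]
Let $\phi(S)$ be a polynomial of degree less than $J$ in the indicators $1_{i\in S}$. Then $\sum_S(-1)^{|S|}\phi(S)=0$, that is,
\begin{equation}\label{e:extra}
\sum_{S\ne\emptyset}(-1)^{|S|+1}\phi(S)=\phi(\emptyset).
\end{equation}
The function $(s-1)\gamma=(s-1)\big(t-s(m-\frac12)\big)$ is such a polynomial, and its value at $S=\emptyset$ is $-t$. Also $Z(S)=O(t^2)$, by corollary~\ref{c:moment}. Lemmas~\ref{l:IE} and~\ref{l:expand} now give
\begin{equation}\label{e:SR}
F(t)=2t-\frac{2t^2}N+O\Big(\frac{t^3}{N^2}\Big)\qquad\text{for }Jm\le t\le N^{c_0}.
\end{equation}

For the next term, assume $t\ge J(J+1)m$, and choose the windows so that every gap has at least $Jm$ sites. By \eqref{e:SR},
$$
H(G_i)=g_i^2+\kappa+O(t^3/N),\qquad \kappa=H(Jm)-\big(Jm+\tfrac12\big)^2 .
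$$
The number $\kappa$ does not depend on $i$ or $S$. Up to $O(t^3/N)$, the expression \eqref{e:Z} is thus a quadratic form in the $g_i$, plus $\kappa s(s-1)-\frac12\binom s3$.

The coefficient of $g_i^2$ in this form is $(s-1)+2\binom{s-1}2=(s-1)^2$. For $i<j$, suppose that the two arcs between the gaps $i$ and $j$ contain $a$ and $b$ other gaps, so that $a+b=s-2$. The coefficient of $g_ig_j$ is
$$
4(a+b)+4\binom a2+4\binom b2+2ab=2(s-1)^2-2(a+1)(b+1).
$$
The product $(a+1)(b+1)$ counts the pairs of windows of $S$ which these two gaps separate. For $\alpha\ne\beta$ in $S$, let $\gamma_{\alpha\beta}$ be the sum of the $g_i$ along the positively oriented arc from $Y_\alpha$ to $Y_\beta$. We obtain
$$
Z(S)=(s-1)^2\gamma^2-2\sum_{\{\alpha,\beta\}\subset S}\gamma_{\alpha\beta}\gamma_{\beta\alpha}+\kappa s(s-1)-\frac12\binom s3+O\Big(\frac{t^3}N\Big).
$$
Now $\gamma_{\alpha\beta}$ equals a constant minus $(m-\frac12)$ times the number of windows of $S$ inside that arc. It is therefore affine in the indicators. So the main term of $Z(S)$ is a polynomial of degree at most $4<J$, and its value at $S=\emptyset$ is $t^2$. Lemmas~\ref{l:IE} and~\ref{l:expand}, together with \eqref{e:extra}, yield
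$$
F(t)=2t\Big(1-\frac tN+\frac{t^2}{N^2}\Big)+O\Big(\frac{t^5}{N^3}\Big).
$$
Since $J(J+1)m=O(\log N)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of corollary~\ref{maincor}]
We have $\sum_{j,k}h(\theta_j-\theta_k)=\sum_t\hat h(t)\,|\Tr U_N^t|^2$. Take expectations, and compare theorem~\ref{main} with \eqref{e:COE}.
\end{proof}

\end{document}
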